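\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{Thompson's group $V$ is not quasi-isometric to $F$ or $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Thompson's group $V$ is quasi-isometric neither to $F$ nor to $T$, and that it does not even embed coarsely into them. The proof relies on an invariant, monotone under coarse embeddings, which measures how much entropy an expander of unbounded degree can carry inside a group. The same invariant separates $V$ from the Brin--Thompson groups $nV$, $n \geq 2$. It also shows that Farley's cubulation of $V$ is optimal: every Lipschitz map from $V$ to a median space, equivariant or not, has compression $O(r/\log r)$. Finally, we construct a quasi-isometric embedding of $T$ into $F$, which completes the determination of which of $F$, $T$, $V$ embed coarsely or quasi-isometrically into which.
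\end{abstract}

\tableofcontents

\section{Introduction}

One of the first things geometric group theory asks about a family of finitely generated groups is which of its members can be told apart by their Cayley graphs. For Thompson's groups $F \subset T \subset V$, this is an old problem. Algebraically, the three groups are easy to distinguish: $F$ is torsion-free, the finite subgroups of $T$ are the finite cyclic groups, and $V$ contains every finite group. We refer to \cite{CFP} for background.

The usual quasi-isometry invariants do not see these differences. The three groups are of type $F_\infty$ \cite{Brown}, have infinite asymptotic dimension, and have linear divergence \cite{GolanSapir}. Their Dehn functions are polynomially bounded \cite{GubaPoly}, and quadratic for $F$ and $T$ \cite{Guba, Migliorini}. They act properly on CAT(0) cube complexes \cite{Farley}, so they embed coarsely into a Hilbert space. Amenability was long a candidate for singling out $F$, but a proof that $F$ is not amenable has recently been announced \cite{OpenAI}. As far as we know, no two of the three groups had been distinguished up to quasi-isometry.

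Our main result separates $V$ from the other two, and also from the higher-dimensional groups $nV$ of Brin \cite{Brin}. Following \cite{BST}, we call a map between finitely generated groups \emph{regular} if it is Lipschitz and its fibres have uniformly bounded cardinality. Injective homomorphisms, quasi-isometric embeddings and coarse embeddings are all regular.

\begin{thm}\label{main:QI}
There is no regular map from $V$ to $F$ or to $T$, and there is no regular map from $nV$ to $V$ for $n \geq 2$. In particular, $V$ is quasi-isometric to none of the groups $F$, $T$ and $nV$, $n \geq 2$.
\end{thm}

Between $F$ and $T$ there is no obstruction of this kind.

\begin{thm}\label{main:TinF}
Thompson's group $T$ embeds quasi-isometrically into $F$.
\end{thm}

The inclusions $F \subset T \subset V$ are known to be undistorted (see Theorem \ref{thm:length}). So, among the six ordered pairs of distinct Thompson groups, four admit a quasi-isometric embedding, and the two with source $V$ admit no coarse embedding.

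We deduce Theorem \ref{main:QI} from a general criterion. To a finitely generated group $G$ we attach a function $\Ex_G$, its \emph{expansion profile}. Roughly speaking, $\Ex_G(r)$ is the logarithm of the size of the largest expander which can be drawn in $G$ with edges of length $r$, with no restriction on the degree; see Definition \ref{def:profile}.

\begin{thm}\label{main:criterion}
Let $G$ and $H$ be finitely generated groups.
\begin{itemize}
\item If there is a regular map $G \to H$, then there is a constant $C$ such that $\Ex_G(r) \leq \Ex_H(Cr)+C$ for every $r>0$.
\item If $H$ embeds quasi-isometrically into a median space, then $\Ex_H(r)=O(r)$.
\end{itemize}
\end{thm}

The profile turns out to be linear for $F$ and $T$, comparable to $r \log r$ for $V$, and superpolynomial for $nV$. The lower bound for $V$ comes from card shuffling. Take $n$ cards, each marked with a residue modulo $n$, and keep the deck sorted by marks. One step consists in adding the same random residue to the marks of a random set of cards and sorting again. This random walk has a spectral gap independent of $n$, and it visits about $n^n$ decks, up to an exponential factor. Yet each step is a product of three riffles, so it has length $O(n)$ in $V$.

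The starting point of this work is the article \cite{Genevois}. There, Genevois proves that $V$ fixes a point whenever it acts on a finite-dimensional CAT(0) cube complex, and contrasts this with Farley's proper action in infinite dimension. It is then natural to ask how faithfully an infinite-dimensional cube complex can reflect the geometry of $V$. The orbits of $F$ and $T$ in Farley's complex are undistorted \cite{BCS, BCST}, whereas Birget's estimates \cite{Birget} show that the orbits of $V$ lose a logarithmic factor. We prove that no other cube complex does better, even if equivariance is given up. The shuffles above lie in a copy of Houghton's group $H_3$ inside $V$, so we state the result for this elementary amenable subgroup. The \emph{compression} of a map $\varphi$ is the function
$$\rho_\varphi(r)= \inf \{ d(\varphi(x),\varphi(y)) \mid d(x,y) \geq r \}.$$

\begin{thm}\label{main:cubical}
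Let $G$ be a finitely generated group which receives a regular map from $H_3$, for instance a group containing $V$. Every Lipschitz map from $G$ to a median space has compression $O(r/\log r)$. For $G=V$, this bound is attained.
\end{thm}

\begin{cor}\label{cor:orbits}
Every isometric action of $V$ on a median space has distorted orbits. In particular, this holds for every action on a CAT(0) cube complex of any dimension.
\end{cor}

Although only a logarithm is lost, the loss is visible in every asymptotic cone. A \emph{uniform embedding} is an injective uniformly continuous map whose inverse is uniformly continuous.

\begin{thm}\label{main:cones}
Let $G$ be as in Theorem \ref{main:cubical}. No ball of positive radius in an asymptotic cone of $G$ embeds uniformly into a Hilbert space. Moreover, $G$ does not embed quasi-isometrically into any Banach space whose unit ball embeds uniformly into a Hilbert space.
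\end{thm}

The second assertion covers the separable Banach lattices of finite cotype \cite[Chapter 9]{BL} and the preduals of von Neumann algebras \cite{Raynaud}. The first implies that no asymptotic cone of $V$ is bi-Lipschitz equivalent to an asymptotic cone of $F$ or $T$ (Remark \ref{rem:cones}).

Several of our ingredients come from earlier work. Spectral gaps were used to obstruct embeddings in \cite{LLR, Gromov}, and to bound the compression of specially constructed groups in \cite{ADS, Austin}; see also the generalised expanders of \cite{Tessera}. The separation and Poincar\'e profiles \cite{BST, HMT} are earlier invariants which are monotone under regular maps. They are computed on subgraphs of the Cayley graph, whereas for us it is essential that the length of the edges tends to infinity. The closest precedents for our random walk are the Fourier-analytic lower bounds for embedding the edit distance into $L^1$, due to Khot and Naor \cite{KhotNaor} and to Krauthgamer and Rabani \cite{KR}, which combine cyclic shifts with noise. The counting argument showing that most permutations of $n$ points have length at least of order $n \log n$ appears in \cite{Birget} for $V$ and in \cite{BCMR} for Houghton's groups. The compression of $F$ was studied in \cite{AGS}. Recent obstructions to \emph{homomorphic} embeddings into $V$, based on Schreier graphs, can be found in \cite{HSZ, BDPR}. Finally, $nV$ has Property (T) for large $n$ \cite{FFSS}, unlike $V$, but Property (T) is not a quasi-isometry invariant.

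We do not settle the last case of the classification.

\begin{question}
Are $F$ and $T$ quasi-isometric?
\end{question}

By Theorem \ref{main:TinF}, a negative answer cannot come from an invariant which is monotone under quasi-isometric embeddings.

Section \ref{section:preliminaries} collects what we need about median spaces, Thompson's groups and expanders. Section \ref{section:shuffles} constructs the shuffles. In Section \ref{section:coarse}, we define the expansion profile and prove Theorems \ref{main:criterion} and \ref{main:QI}. Theorems \ref{main:cubical} and \ref{main:cones} are proved in Section \ref{section:cubical}, and Theorem \ref{main:TinF} in Section \ref{section:TinF}.

\section{Preliminaries}\label{section:preliminaries}

All logarithms are in base $2$. A finitely generated group $G$ is endowed with the word metric $d(g,h)=|g^{-1}h|_G$ of a finite symmetric generating set. We fix a constant $D_G \geq 2$ such that every ball of radius $R \geq 0$ in $G$ has at most $D_G^R$ elements.

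\subsection{Median spaces}

A metric space is \emph{median} if, for any three points $x_1,x_2,x_3$, there is a unique point $m$ such that $d(x_i,x_j)=d(x_i,m)+d(m,x_j)$ for all $i \neq j$. Examples include real $L^1$-spaces and vertex sets of CAT(0) cube complexes with the combinatorial metric. We only use the following property.

\begin{lemma}\label{lem:median}
For every median space $X$, there is a map $\psi$ from $X$ to a Hilbert space such that $\|\psi(x)-\psi(y)\|^2=d(x,y)$ for all $x,y \in X$.
\end{lemma}

\begin{proof}
Every median space embeds isometrically into some $L^1(\Omega)$; see \cite{CDH}. Send $f \in L^1(\Omega)$ to the function $(\omega,t) \mapsto \one_{t<f(\omega)}-\one_{t<0}$, which lies in $L^2(\Omega \times \R)$.
\end{proof}

\subsection{Thompson's groups}

Let $\mathfrak{C}=\{0,1\}^{\mathbb{N}}$. For a finite binary word $u$, let $\iota_u : \mathfrak{C} \to \mathfrak{C}$ be the map $w \mapsto uw$. Given a homeomorphism $g$ of $\mathfrak{C}$, we say that $u$ is \emph{good} for $g$ if $g \circ \iota_u = \iota_v$ for some word $v$, and \emph{bad} otherwise. Every extension of a good word is good.

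\begin{definition}
\emph{Thompson's group $V$} is the group of homeomorphisms of $\mathfrak{C}$ with only finitely many bad words. The subgroup $F$ consists of the elements preserving the lexicographic order, and the subgroup $T$ of those preserving the induced cyclic order.
\end{definition}

We write $c(g)$ for the number of bad words of $g \in V$. This is the number of carets in either tree of the reduced tree pair diagram of $g$, so $c(g)=c(g^{-1})$. The next statement gathers results of Burillo, Cleary and Stein \cite{BCS} for $F$, of Burillo, Cleary, Stein and Taback \cite{BCST} for $T$, and of Birget \cite{Birget} for $V$.

\begin{thm}\label{thm:length}
There is a constant $C \geq 1$ such that
\begin{itemize}
\item $c(g)/C \le |g|_G \leq C \, c(g)$ for $G \in \{F,T\}$ and $g \in G$;
\item $c(g)/C \leq |g|_V \leq C \, c(g) \log(2+c(g))$ for $g \in V$.
\end{itemize}
\end{thm}

The following lemma is the part of Farley's construction \cite{FarleyHilbert, Farley} that we need.

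\begin{lemma}\label{lem:Farley}
There is a map $\varphi_0$ from $V$ to an $\ell^1$-space such that $\|\varphi_0(g)-\varphi_0(h)\|_1=2c(g^{-1}h)$ for all $g,h \in V$.
\end{lemma}

\begin{proof}
Set $W(g)=\{ g \circ \iota_u \mid u \text{ a word}\}$. The map $g \circ \iota_u$ belongs to $W(h)$ if and only if $u$ is good for $h^{-1}g$. Hence $|W(g) \setminus W(h)|=c(h^{-1}g)$, and we can take $\varphi_0(g)=\one_{W(g)}-\one_{W(1)}$.
\end{proof}

Together with Theorem \ref{thm:length}, this gives:

\begin{cor}\label{cor:Farley}
The restrictions of $\varphi_0$ to $F$ and $T$ are quasi-isometric embeddings. On $V$, the map $\varphi_0$ is Lipschitz, and $\rho_{\varphi_0}(r) \geq r/(C\log(2+r))$ for some constant $C$ and every $r \geq 0$.
\end{cor}

\subsection{Expanders}

Our expanders are weighted, and their degrees are not bounded.

\begin{definition}
Let $\lambda>0$. A \emph{$\lambda$-expander} is a finite set $A$ with a probability measure $\nu$ on $A \times A$ such that every map $\psi$ from $A$ to a Hilbert space satisfies
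\begin{equation}\label{eq:Poincare}
\frac{1}{|A|^2} \sum_{a,b \in A} \|\psi(a)-\psi(b)\|^2 \leq \frac{1}{\lambda} \sum_{a,b \in A} \nu(a,b) \|\psi(a)-\psi(b)\|^2.
\end{equation}
The pairs in the support of $\nu$ are called the \emph{edges} of $A$.
\end{definition}

The examples we need come from abelian groups, through a standard computation.

\begin{lemma}\label{lem:Fourier}
Let $A$ be a finite abelian group and $s$ a random element of $A$. Suppose that $1- \mathrm{Re} \, \E \chi(s) \geq \lambda$ for every non-trivial character $\chi$. Let $\nu$ be the law of $(a,a+s)$, where $a$ is uniform and independent of $s$. Then $(A,\nu)$ is a $\lambda$-expander.
\end{lemma}

\begin{proof}
Complexify the Hilbert space and write $\psi=\sum_\chi \chi \cdot \widehat{\psi}(\chi)$. By Parseval's identity, the left-hand side of (\ref{eq:Poincare}) equals $2 \sum_{\chi \neq 1} \|\widehat{\psi}(\chi)\|^2$. The sum on the right-hand side equals
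$$\sum_\chi \E |1-\chi(s)|^2 \, \|\widehat{\psi}(\chi)\|^2 = 2 \sum_{\chi \neq 1} \left(1- \mathrm{Re} \, \E \chi(s) \right) \|\widehat{\psi}(\chi)\|^2,$$
and the inequality follows.
\end{proof}

\section{Shuffles in Thompson's group $V$}\label{section:shuffles}

In this section, we draw large expanders with short edges in $V$. We work in the following subgroup.

\begin{definition}
\emph{Houghton's group $H_3$} is the group of permutations of $\{1,2,3\} \times \{0,1,2,\ldots\}$ which, outside a finite set, act on each of the three rays by a translation of that ray.
\end{definition}

This group is finitely generated \cite{Brown}, and it embeds into $V$. Indeed, set $x_1=0$, $x_2=10$ and $x_3=11$. Identify the point $(a,j)$ with the set of sequences beginning with $x_a1^j0$, and let $H_3$ permute these sets by prefix replacements. For every element of $H_3$, the words $x_a1^j$ are good when $j$ is large, so we obtain an element of $V$.

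We view the three rays as stacks, the point $(a,j)$ being the slot at depth $j$ in stack $a$. For $a \neq b$, the \emph{move} $\sigma_{ab} \in H_3$ is defined by
$$(a,0) \mapsto (b,0), \qquad (a,j+1) \mapsto (a,j), \qquad (b,j) \mapsto (b,j+1) \qquad (j \geq 0),$$
and by the identity on the third stack. It transfers the top of stack $a$ to the top of stack $b$. We choose a generating set of $H_3$ containing the six moves.

Write $[n]=\{0,\ldots,n-1\}$, and identify $\mathrm{Sym}(n)$ with the subgroup of $H_3$ supported on $\{1\} \times [n]$. We think of $\pi \in \mathrm{Sym}(n)$ as a \emph{deck} of cards numbered by $[n]$, with the card $\pi(j)$ at depth $j$. Two decks \emph{differ by a riffle} if the cards can be split into two classes, each of which appears in the same order in both decks.

Our first lemma says that riffles have linear length.

\begin{lemma}\label{lem:riffle}
If $\pi,\pi' \in \mathrm{Sym}(n)$ differ by a riffle, then $d(\pi,\pi') \leq 2n$ in $H_3$.
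\end{lemma}

\begin{proof}
Place the deck $\pi$ in the first $n$ slots of stack $1$. With $n$ moves, deal the cards of the first class onto stack $2$ and those of the second class onto stack $3$. This reverses the order of each class. With $n$ more moves, build the deck $\pi'$ on stack $1$ from the bottom up. This is possible because, at each stage, the card required is the last remaining card of its class, and so it lies on top of its stack.

Only cards have been transferred, and each stack ends with as many cards as it had initially. So the product of these $2n$ moves fixes every slot outside $\{1\} \times [n]$. It sends the depth of each card in $\pi$ to its depth in $\pi'$, so it equals $(\pi')^{-1}\pi$.
\end{proof}

Now, for $n \geq 1$ and $m \geq 2$, let $A(n,m)$ be the abelian group of all functions $[n] \to \Z/m\Z$. Consider the random element $s=t \one_S$, where $t \in \Z/m\Z$ and $S \subset [n]$ are uniform and independent. We endow $A(n,m)$ with the measure of Lemma \ref{lem:Fourier}, so that its edges are the pairs $(f,f+t\one_S)$.

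Our second lemma provides a spectral gap independent of $n$ and $m$.

\begin{lemma}\label{lem:gap}
$A(n,m)$ is a $\frac14$-expander.
\end{lemma}

\begin{proof}
A non-trivial character has the form $\chi(f)=\prod_i \chi_i(f(i))$, where the $\chi_i$ are characters of $\Z/m\Z$ and some $\chi_j$ is non-trivial. Averaging over $S$ first, and then using the Cauchy--Schwarz inequality, we obtain
$$|\E \chi(s)| = \left| \E_t \prod_{i \in [n]} \frac{1+\chi_i(t)}{2} \right| \leq \E_t \left| \frac{1+\chi_j(t)}{2} \right| \leq \left( \E_t \frac{1+ \mathrm{Re}\, \chi_j(t)}{2} \right)^{1/2} = \frac{1}{\sqrt{2}}.$$
As $1-1/\sqrt{2}>1/4$, Lemma \ref{lem:Fourier} applies.
\end{proof}

Represent residues modulo $m$ by $0,\ldots,m-1$. For $f \in A(n,m)$, let $\theta(f) \in \mathrm{Sym}(n)$ be the deck in which the cards $i$ are listed according to the lexicographic order of the pairs $(f(i),i)$.

Our third lemma shows that the map $\theta$ has short edges and small fibres.

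\begin{lemma}\label{lem:theta}
The map $\theta : A(n,m) \to H_3$ sends every edge to a pair of points at distance at most $6n$, and each of its fibres has at most $2^{n+m}$ elements.
\end{lemma}

\begin{proof}
Let $f'=f+t\one_S$ with $0 \leq t<m$. Split the cards into three sets:
$$R=[n] \setminus S, \qquad S_0=\{ i \in S \mid f(i)<m-t\}, \qquad S_1=\{ i \in S \mid f(i) \geq m-t\}.$$
On these sets, the integer $f'(i)-f(i)$ equals $0$, $t$ and $t-m$ respectively. So each of the three sets appears in the same order in $\theta(f)$ and in $\theta(f')$, and we give it this order. Moreover, the cards of $S_0$ precede those of $S_1$ in $\theta(f)$, and they follow them in $\theta(f')$. Consider the four decks
$$\theta(f), \qquad R\,S_0\,S_1, \qquad R\,S_1\,S_0, \qquad \theta(f').$$
Any two consecutive decks differ by a riffle: the classes are $R$ and $S$ for the first and third steps, and $R \cup S_0$ and $S_1$ for the second. Lemma \ref{lem:riffle} gives $d(\theta(f),\theta(f')) \leq 6n$.

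Next, $f$ is determined by the deck $\theta(f)$ together with the sequence of the values of $f$ read along this deck. This sequence is non-decreasing, so there are at most $\binom{n+m-1}{n} \leq 2^{n+m}$ possibilities for it.
\end{proof}

\section{Coarse rigidity}\label{section:coarse}

We now define our invariant. The \emph{entropy} of a map $\theta$ from a non-empty finite set $A$ to a group $G$ is
$$h(\theta)= \log |A| - \log \max_{g \in G} |\theta^{-1}(g)|.$$

\begin{definition}\label{def:profile}
Let $G$ be a finitely generated group and $r>0$. A map $\theta : A \to G$ is \emph{$r$-admissible} if, for some $\lambda>0$, the set $A$ is a $\lambda$-expander and $d(\theta(a),\theta(b)) \leq \lambda r$ for every edge $(a,b)$. The \emph{expansion profile} of $G$ is
$$\Ex_G(r)= \sup \{ h(\theta) \mid \theta \text{ is $r$-admissible} \} \in [0,+\infty].$$
\end{definition}

Any finite set $A$ is a $1$-expander for the uniform measure on $A \times A$. Applying this to a ball of radius $r/2$, we see that the profile of a group of exponential growth is at least linear. The next lemma gives upper bounds.

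\begin{lemma}\label{lem:key}
Let $G$ be a finitely generated group and $\varphi$ an $L$-Lipschitz map from $G$ to a median space. If $\theta : A \to G$ is $r$-admissible and $h(\theta) \geq 1$, then
$$\rho_\varphi \left( \frac{h(\theta)-1}{\log D_G} \right) \leq 2Lr.$$
\end{lemma}

\begin{proof}
Set $R=(h(\theta)-1)/\log D_G$, and let $a,b \in A$ be uniform and independent. The point $\theta(b)$ takes any given value with probability at most $2^{-h(\theta)}$. So it lies within distance $R$ of $\theta(a)$ with probability at most $D_G^R \, 2^{-h(\theta)}=1/2$. Consequently,
$$\E \, d\big(\varphi(\theta(a)),\varphi(\theta(b))\big) \geq \rho_\varphi(R)/2.$$
On the other hand, $\varphi \circ \theta$ sends every edge to a pair of points at distance at most $L \lambda r$. Apply (\ref{eq:Poincare}) to $\psi \circ \varphi \circ \theta$, where $\psi$ is given by Lemma \ref{lem:median}. It shows that the same expectation is at most $Lr$.
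\end{proof}

\begin{proof}[Proof of Theorem \ref{main:criterion}]
Let $\kappa : G \to H$ be $L$-Lipschitz, with $L \geq 1$, and suppose that its fibres have at most $M$ elements. If $\theta : A \to G$ is $r$-admissible, then $\kappa \circ \theta$ is $Lr$-admissible and $h(\kappa \circ \theta) \geq h(\theta)- \log M$. Hence $\Ex_G(r) \leq \Ex_H(Lr)+ \log M$, which gives the first assertion because profiles are non-decreasing.

For the second assertion, let $\varphi$ be a quasi-isometric embedding of $H$ into a median space. Since $H$ is uniformly discrete, there is some $K$ such that $\varphi$ is $K$-Lipschitz and $\rho_\varphi(R) \geq R/K-K$ for every $R$. By Lemma \ref{lem:key}, every $r$-admissible map to $H$ has entropy at most $1+K^2(2r+1)\log D_H$.
\end{proof}

We can now compute the profiles of Thompson's groups. The symbol $\asymp$ denotes equality up to multiplicative constants for large $r$.

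\begin{prop}\label{prop:profiles}
We have $\Ex_F(r) \asymp \Ex_T(r) \asymp r$ and $\Ex_{H_3}(r) \asymp \Ex_V(r) \asymp r \log r$.
\end{prop}

\begin{proof}
For $F$ and $T$, the lower bound follows from exponential growth, and the upper bound from Corollary \ref{cor:Farley} and Theorem \ref{main:criterion}.

Taking $m=n$ in Lemmas \ref{lem:gap} and \ref{lem:theta}, we obtain the following statement, which will be used again later.

\begin{fact}\label{fact:admissible}
For every $n \geq 2$, the map $\theta : A(n,n) \to H_3$ is $24n$-admissible, and $h(\theta) \geq n \log n-2n$.
\end{fact}

So the profile of $H_3$ is at least of order $r \log r$. Conversely, let $\theta$ be an $r$-admissible map to $V$ with $h(\theta) \geq 1$, and set $R=(h(\theta)-1)/\log D_V$. Lemma \ref{lem:key} and Corollary \ref{cor:Farley} give $R/\log(2+R)=O(r)$, hence $h(\theta)=O(r \log r)$, with constants independent of $\theta$. Since the inclusion $H_3 \subset V$ is regular, Theorem \ref{main:criterion} shows that both bounds hold for both groups.
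\end{proof}

Recall that $2V$ is the group of the homeomorphisms of $\mathfrak{C}^2$ which are locally of the form $(uw,u'w') \mapsto (vw,v'w')$, for finite words $u,u',v,v'$. It is finitely generated \cite{Brin}, and it is a subgroup of $nV$ for every $n \geq 2$. The next proof combines the simulation of Boolean circuits in $2V$, an idea used by Birget \cite{Birget2V}, with the isolation argument of Valiant and Vazirani \cite{VV}.

\begin{prop}\label{prop:2V}
There is a constant $C$ such that $\Ex_{2V}(Ck^5) \geq 2^k$ for every $k \geq 2$.
\end{prop}

\begin{proof}
Write a point of $\mathfrak{C}^2$ as $(x_1x_2x_3 \cdots, \, x_0x_{-1}x_{-2} \cdots)$ with $x_i \in \FF$. The shift of the sequence $(x_i)_{i \in \Z}$ belongs to $2V$. So does every bijection which reads and modifies only a fixed finite set of coordinates.

Let $A$ be the group of all functions $\FF^k \to \FF$. For $f \in A$, let $\theta(f) \in 2V$ be the map which replaces $x_0$ with $x_0+f(x_1,\ldots,x_k)$. Then $\theta$ is an injective homomorphism, so $h(\theta)=2^k$.

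\begin{claim}\label{claim:affine}
For every affine subspace $E \subset \FF^k$, the element $\theta(\one_E)$ has length $O(k^4)$.
\end{claim}

For $1 \leq i<k$, the exchange of $x_i$ and $x_{i+1}$ has length $O(k)$, since it is conjugate to the exchange of $x_1$ and $x_2$ by a power of the shift of exponent less than $k$ in absolute value. Call \emph{elementary} the maps $x_i \mapsto x_i+1$ and $x_i \mapsto x_i+x_j$, where $1 \leq i,j \leq k$ and $i \neq j$. Each of them is conjugate to $x_1 \mapsto x_1+1$ or to $x_1 \mapsto x_1+x_2$ by a product of at most $2k$ such exchanges, so it has length $O(k^2)$. By Gaussian elimination, every affine bijection of $\FF^k$ is a product of $O(k^2)$ elementary maps, so it has length $O(k^4)$.

After conjugating by such a bijection, we may assume that $E$ is the subspace $E_j=\{x_1= \cdots =x_j=0\}$ for some $0 \leq j \leq k$. The elements $\theta(\one_{E_0})$ and $\theta(\one_{E_1})$ do not depend on $k$. Let $\alpha \in 2V$ act on the first factor by $0w \mapsto 00w$, $10w \mapsto 01w$, $11w \mapsto 1w$, and trivially on the second. For $j \geq 1$, we have $\theta(\one_{E_j})=\alpha^{j-1}\theta(\one_{E_1})\alpha^{1-j}$, which has length $O(k)$. This proves the claim.

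\medskip
Now choose $j \in \{1,\ldots,k+1\}$ uniformly, then choose a uniform affine map $\ell : \FF^k \to \FF^j$, and set $s=\one_E$ with $E=\ell^{-1}(0)$. The set $E$ is either empty or an affine subspace.

\begin{claim}\label{claim:isolation}
Every non-trivial character $\chi$ of $A$ satisfies $1-\E \chi(s) \geq \frac{3}{8(k+1)}$.
\end{claim}

There is a non-empty set $Z \subset \FF^k$ such that $\chi(\one_E)=(-1)^{|Z \cap E|}$. Condition on the value of $j$ for which $p=2^{-j}|Z|$ lies in $(1/4,1/2]$. The events $\{z \in E\}$, $z \in Z$, then have probability $2^{-j}$ and are pairwise independent. So the probability that exactly one of them occurs is at least
$$|Z| \left( 2^{-j}-(|Z|-1)2^{-2j} \right) \geq p-p^2 \geq 3/16.$$
When this happens $1-\chi(s)=2$, and $1-\chi(s)$ is never negative. This proves the claim.

\medskip
By Lemma \ref{lem:Fourier} and Claim \ref{claim:isolation}, $A$ is a $\frac{3}{8(k+1)}$-expander. By Claim \ref{claim:affine}, $\theta$ sends its edges to pairs of points at distance $O(k^4)$. So $\theta$ is $O(k^5)$-admissible.
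\end{proof}

\begin{proof}[Proof of Theorem \ref{main:QI}]
By Theorem \ref{main:criterion} and Proposition \ref{prop:profiles}, a regular map from $V$ to $F$ or $T$ would give $r \log r=O(r)$. A regular map from $nV$ to $V$ would restrict to a regular map on $2V$, and Proposition \ref{prop:2V} would then give $2^k=O(k^5 \log k)$. Both estimates are false. Finally, quasi-isometries between finitely generated groups are regular, and so are their quasi-inverses.
\end{proof}

\section{Cubical rigidity}\label{section:cubical}

Throughout this section, $G$ is a finitely generated group and $\kappa : H_3 \to G$ is an $L$-Lipschitz map, with $L \geq 1$, whose fibres have at most $M$ elements.

\begin{proof}[Proof of Theorem \ref{main:cubical}]
Let $\varphi$ be a $K$-Lipschitz map from $G$ to a median space. By Fact \ref{fact:admissible}, the map $\kappa \circ \theta : A(n,n) \to G$ is $24Ln$-admissible. Its entropy is at least $n \log n-2n-\log M$, which exceeds $1+\frac12 n \log n$ for large $n$. So Lemma \ref{lem:key} gives
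$$\rho_\varphi \left( \frac{n \log n}{2 \log D_G} \right) \leq 48KLn$$
for every large $n$. Given a large $r$, let $n$ be the least integer such that $n \log n \geq 2r \log D_G$. Then $n=O(r/\log r)$. Since $\rho_\varphi$ is non-decreasing, we conclude that $\rho_\varphi(r)=O(r/\log r)$. For $G=V$, the map $\varphi_0$ attains this bound by Corollary \ref{cor:Farley}.
\end{proof}

Corollary \ref{cor:orbits} follows, because orbit maps are Lipschitz.

The expanders used so far grow with the scale. To pass to an asymptotic cone, we need a fixed expander to appear at all large scales. This is achieved by a random choice of the marks.

\begin{prop}\label{prop:allscales}
There are constants $\beta,C>0$ with the following property. For every large $k$, there exist a $\frac14$-expander $A_k$ and a set $P_k \subset A_k \times A_k$ containing at least half of the pairs such that, for every large $n$, some map $\Theta : A_k \to G$ satisfies:
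\begin{itemize}
\item $d(\Theta(u),\Theta(v)) \leq Cn$ for every edge $(u,v)$;
\item $d(\Theta(u),\Theta(v)) \leq Ckn$ for all $u,v \in A_k$;
\item $d(\Theta(u),\Theta(v)) \geq \beta kn$ for every $(u,v) \in P_k$.
\end{itemize}
\end{prop}

\begin{proof}
Set $C=6L$ and $\beta=1/(4 \log D_G)$. For $k \geq 5$, put $m=2^k$ and $A_k=A(m,m)$. Let $P_k$ be the set of the pairs $(u,v)$ such that the function $v-u$ takes no value more than $\sqrt{m}$ times. If $j=\lfloor \sqrt{m} \rfloor+1$, the proportion of the pairs outside $P_k$ is at most $m \binom{m}{j} m^{-j} \leq m/j!$, which is less than $1/2$ for large $k$.

Choose $a_i \in \Z/m\Z$ and $b_i \in [m]$, for $i \in [n]$, uniformly and independently. For $u \in A_k$, define $f_u \in A(n,m)$ and $\Theta(u) \in G$ by
$$f_u(i)=a_i+u(b_i), \qquad \Theta(u)=\kappa(\theta(f_u)),$$
where $\theta$ is the map of Lemma \ref{lem:theta}. If $v=u+t\one_S$, then $f_v=f_u+t\one_{S'}$ with $S'=\{i \mid b_i \in S\}$. So the first item follows from Lemma \ref{lem:theta}. Expanding residues in base $2$, we can write every element of $A_k$ as $\sum_{l<k} 2^l \one_{S_l}$. So any two points of $A_k$ are joined by $k$ edges, and the second item follows.

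Fix $(u,v) \in P_k$. Whatever the values of the $b_i$, the function $f_u$ is uniform, so it is independent of the $b_i$. Conditionally on $f_u$, the values
$$f_v(i)=f_u(i)+(v-u)(b_i), \qquad i \in [n],$$
are therefore independent, and each of them equals a given residue with probability at most $m^{-1/2}$. So $f_v$ equals a given function with conditional probability at most $2^{-kn/2}$.

The ball of radius $\beta kn$ around $\Theta(u)$ has at most $2^{kn/4}$ points. By Lemma \ref{lem:theta}, each of them has at most $M2^{n+m}$ preimages under $\kappa \circ \theta$. Hence the third item fails for $(u,v)$ with probability at most
$$2^{kn/4} \cdot M2^{n+m} \cdot 2^{-kn/2} \leq M2^{m-n/4}.$$
This tends to $0$ as $n \to \infty$, while $P_k$ is a fixed finite set. So, for large $n$, some choice of the $a_i$ and $b_i$ works for all the pairs in $P_k$.
\end{proof}

The passage from expanders to uniform embeddings of balls is standard; compare \cite{Ozawa}.

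\begin{proof}[Proof of Theorem \ref{main:cones}]
Both assertions rely on the following observation.

\begin{claim}\label{claim:uniform}
Let $Y$ be a metric space and $\delta>0$. Suppose that, for every large $k$, some map $A_k \to Y$ sends the edges to pairs at distance $O(1/k)$, and the pairs of $P_k$ to pairs at distance at least $\delta$. Then $Y$ does not embed uniformly into a Hilbert space.
\end{claim}

Indeed, compose these maps with a uniform embedding, and consider (\ref{eq:Poincare}) with $\lambda=1/4$. By uniform continuity, the right-hand side tends to $0$ as $k \to \infty$. By uniform continuity of the inverse, the left-hand side stays bounded away from $0$. This contradiction proves the claim.

\medskip
Consider an asymptotic cone of $G$ with scaling factors $d_j \to \infty$, and a ball of radius $\varepsilon>0$ in it, centred at the class of a sequence $(o_j)$. Fix a large $k$. For every large $j$, apply Proposition \ref{prop:allscales} with $n=\lfloor \varepsilon d_j/(2Ck) \rfloor$, and translate the resulting map so that it sends $0$ to $o_j$. The ultralimit of these maps takes its values within distance $\varepsilon/2$ of the centre. It sends the edges to pairs at distance at most $\varepsilon/(2k)$, and the pairs of $P_k$ to pairs at distance at least $\beta\varepsilon/(2C)$. So Claim \ref{claim:uniform} applies to the ball.

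Next, let $\varphi$ be a quasi-isometric embedding of $G$ into a Banach space, say $K$-Lipschitz with $\rho_\varphi(R) \geq R/K-K$. Fix a large $k$, and then a large $n$. The map
$$u \mapsto \frac{\varphi(\Theta(u))-\varphi(\Theta(0))}{KCkn}$$
takes its values in the closed unit ball. It sends the edges to pairs at distance at most $1/k$, and the pairs of $P_k$ to pairs at distance at least $\beta/(2K^2C)$. So Claim \ref{claim:uniform} applies to the unit ball.
\end{proof}

\begin{remark}\label{rem:cones}
By Lemmas \ref{lem:median} and \ref{lem:Farley} and Theorem \ref{thm:length}, each of $F$ and $T$ admits a map $\psi$ to a Hilbert space such that $\|\psi(g)-\psi(h)\|^2$ is comparable to $d(g,h)$. Dividing by $\sqrt{d_j}$ and taking an ultralimit, we get a map with the same property on any asymptotic cone. So the asymptotic cones of $F$ and $T$ embed uniformly into Hilbert spaces. Consequently, none of them contains a bi-Lipschitz copy of a ball of an asymptotic cone of $V$.
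\end{remark}

\section{Embedding $T$ into $F$}\label{section:TinF}

In this last section, we use the piecewise affine descriptions of $F$ and $T$ \cite{CFP}. The idea is to unroll four turns of a homeomorphism of the circle, and to normalise the domain of the resulting map by a chart which depends on the base point in a controlled way.

A \emph{standard interval} is an interval $[j2^{-k},(j+1)2^{-k}]$ with $j,k \in \Z$. It is \emph{good} for an increasing map if this map sends it affinely onto a standard interval, and \emph{bad} otherwise. The halves of a good interval are good.

After rescaling, $F$ is the group of the increasing piecewise affine homeomorphisms of $[0,4]$ which have finitely many breakpoints, all dyadic, and whose slopes are powers of $2$. For $f \in F$, the integer $c(f)$ is the number of bad intervals in $[0,4]$. Similarly, an element $g \in T$ is a homeomorphism of $\R/\Z$. If $\tilde{g}$ is a lift of $g$ to $\R$, then $c(g)$ is the number of bad intervals of $\tilde{g}$ contained in $[j,j+1]$, for any $j \in \Z$. A bad interval of length $2^{-k} \leq 1$ lies in a chain of $k+1$ bad intervals of length at most $1$. Hence:

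\begin{fact}\label{fact:small}
Every standard interval of length at most $2^{-c(g)}$ is good for $\tilde{g}$.
\end{fact}

Fix $p \in \Z[1/2]$. Among the standard intervals of length at most $1$ contained in the open interval $(p,p+4)$, call \emph{tiles} the maximal ones. They cover $(p,p+4)$, have disjoint interiors, and accumulate exactly at the two endpoints. We list them in increasing order as $J_i(p)$, $i \in \Z$, with
$$J_0(p)=[\lfloor p \rfloor+1,\lfloor p \rfloor+2].$$
The tiles of length $1$ are $J_0(p)$, $J_1(p)$ and, if $p \notin \Z$, $J_2(p)$. The other tiles are described as follows.
\begin{itemize}
\item The tiles to their left are the right halves of the standard intervals of length at most $1$ whose left half $[a,b]$ satisfies $a \leq p<b$.
\item The tiles to their right are the left halves of the standard intervals of length at most $1$ whose right half $[a,b]$ satisfies $a<p+4 \leq b$.
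\end{itemize}
In each of these two families, the lengths strictly decrease towards the endpoint. So $J_i(p)$ has length at most $2^{2-|i|}$. For $p=0$ and $i \geq 1$, we have
\begin{equation}\label{eq:tiles}
J_{-i}(0)=[2^{-i},2^{1-i}], \qquad J_i(0)=[4-2^{2-i},4-2^{1-i}].
\end{equation}

Let $r_p : [0,4] \to [p,p+4]$ be the increasing homeomorphism which sends each $J_i(0)$ affinely onto $J_i(p)$. Since $p$ is dyadic, the tiles near $p$ are the intervals $[p+2^{-l},p+2^{1-l}]$ with $l$ large, and similarly near $p+4$. So $r_p$ is affine near $0$ and near $4$. Consequently, it has finitely many breakpoints, all dyadic, and its slopes are powers of $2$. Also, $r_{p+1}=r_p+1$. Every standard interval contained in $(0,4)$ has length at most $1$, and thus lies in a tile. Hence:

\begin{fact}\label{fact:chart}
The map $r_p$ is affine on each standard interval contained in $(0,4)$. It induces a bijection from these intervals to the standard intervals of length at most $1$ contained in $(p,p+4)$.
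\end{fact}

\begin{proof}[Proof of Theorem \ref{main:TinF}]
Given $t \in T$, choose a lift $\tilde{t}$ and set
$$\Phi(t)=\tilde{t} \circ r_p, \qquad \text{where } p=\tilde{t}^{-1}(0).$$
This is an element of $F$. It does not depend on the lift, because $r_{p+1}=r_p+1$.

Let $t,t' \in T$, with lifts $\tilde{t},\tilde{t}'$ vanishing at $p$ and $q$ respectively. Set $g=t^{-1}t'$ and $\tilde{g}=\tilde{t}^{-1}\tilde{t}'$, so that $\tilde{g}(q)=p$. Then
$$f:=\Phi(t)^{-1}\Phi(t')=r_p^{-1} \circ \tilde{g} \circ r_q.$$
By Theorem \ref{thm:length}, it suffices to prove that
$$c(g) \leq c(f) \leq 7c(g)+7.$$
This follows from the next two claims.

\begin{claim}
The number of bad intervals of $f$ contained in $(0,4)$ lies between $c(g)$ and $5c(g)$.
\end{claim}

The map $\tilde{g}$ sends $(q,q+4)$ onto $(p,p+4)$, and it sends intervals of length at most $1$ to intervals of length at most $1$. By Fact \ref{fact:chart}, a standard interval $I \subset (0,4)$ is therefore bad for $f$ if and only if $r_q(I)$ is bad for $\tilde{g}$. So we are counting the bad intervals of $\tilde{g}$ of length at most $1$ in $(q,q+4)$. This open interval contains a standard interval of length $1$ and meets at most five of them, which proves the claim.

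\begin{claim}
At most $2c(g)+7$ bad intervals of $f$ contain $0$ or $4$.
\end{claim}

Set $j=c(g)+3$. The tile $J_{-j}(q)$ is the right half of a standard interval $K$ of length at most $2^{3-j}=2^{-c(g)}$. By Fact \ref{fact:small}, $\tilde{g}$ sends $K$ affinely onto a standard interval, which has length at most $1$. Since $\tilde{g}(q)=p$, the description of the tiles shows that there is some $j' \geq 1$ such that $\tilde{g}$ sends $J_{-j-i}(q)$ affinely onto $J_{-j'-i}(p)$ for every $i \geq 0$. So $f$ sends $J_{-j-i}(0)$ affinely onto $J_{-j'-i}(0)$ for every $i \geq 0$. By (\ref{eq:tiles}), $f$ sends $[0,2^{1-j}]$ linearly onto $[0,2^{1-j'}]$. Hence at most $j+1$ bad intervals contain $0$.

In the same way, $J_j(q)$ is the left half of a standard interval of length at most $2^{-c(g)}$. So there is some $j'' \geq 2$ such that $f$ sends $J_{j+i}(0)$ affinely onto $J_{j''+i}(0)$ for every $i \geq 0$. By (\ref{eq:tiles}), the interval $[4-2^{2-j},4]$ is good for $f$, and at most $j$ bad intervals contain $4$. Since $2j+1=2c(g)+7$, this proves the claim and the theorem.
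\end{proof}

\end{document}
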